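\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Mc}{\mathcal M}
\newcommand{\vv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\curr}[1]{[\![#1]\!]}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spn}{span}

\title[Rademacher's theorem and integral currents in step two]
{Rademacher's theorem and integral currents in step-two Carnot groups
via projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

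\begin{document}

\begin{abstract}
We prove Rademacher's theorem for intrinsic Lipschitz graphs of higher
codimension in Carnot groups of step two, under a bracket-generating
condition on the direction of the graph. The condition always holds in
quaternionic Heisenberg groups, and it is necessary and sufficient in
products of Heisenberg groups and Euclidean spaces. We also prove the
compactness and boundary rectifiability theorems for integer currents of
codimension $k$ in every step-two group that has a regular isotropic
$k$-plane. The proofs project the current to integer-valued functions,
which for the last two theorems are analogous to those used by Del Nin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Intrinsic Lipschitz graphs play in Carnot groups the role that Lipschitz
submanifolds play in $\R^n$. Whether they are differentiable almost
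everywhere is a basic question of the theory, and in higher codimension
the answer is known to depend on the group.

Let $\G=E\oplus Z$ be a Carnot group of step two, with horizontal layer
$E$ and second layer $Z=[E,E]$. We consider graphs in the direction of an
\emph{isotropic} $k$-plane $V\subset E$, meaning that $[V,V]=0$. These
graphs have codimension $k$. For $H\subset E$ let
$C(H):=\{x\in E:[x,H]=0\}$. We call $V$ \emph{admissible} if it has a basis
$v_1,\dots,v_k$ such that
\begin{equation}\label{eq:adm}
[C(H_i),C(H_i)]=Z\quad\text{for every $i$,}\qquad\text{where }
H_i:=\spn\{v_l:l\ne i\}.
\end{equation}
Our first result is the following.

\begin{theorem}[Rademacher's theorem]\label{thm:rad}
If $V$ is admissible, then every intrinsic Lipschitz graph in the
direction $V$ is intrinsically differentiable almost everywhere.
\end{theorem}

For $\lambda\in Z^*$ write $\omega_\lambda:=\lambda([\cdot,\cdot])$. We say
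that $V$ has the \emph{Rademacher property} if the conclusion of
Theorem~\ref{thm:rad} holds.

\begin{corollary}\label{cor:ex}
Let $V\subset E$ be an isotropic $k$-plane.
\begin{enumerate}
\item[(i)] If $\G$ is a quaternionic Heisenberg group, then $V$ has the
Rademacher property.
\item[(ii)] The same holds in any $\G$ such that
$\operatorname{rank}\omega_\lambda>2(k-1)\dim Z$ for all $\lambda\neq0$.
\item[(iii)] Let $\G=\He^{n_1}\times\dots\times\He^{n_s}\times\R^d$, and
let $V^a$ be the projection of $V$ to the factor $\He^{n_a}$. Then $V$ has
the Rademacher property if and only if there is no $a$ with
$\dim V^a=n_a<k$.
\end{enumerate}
\end{corollary}

The second result concerns currents in the sense of Rumin (see
Section~\ref{sec:rumin}). Following Gromov \cite{Gr}, an isotropic plane
$V$ is \emph{regular} if $x\mapsto[\cdot,x]|_V$ maps $E$ onto $\Hom(V,Z)$.
In that case $[v_i,C(H_i)]=Z$ for every basis, so $V$ is admissible.
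Regular $k$-planes exist in the $n$-th Heisenberg and quaternionic
Heisenberg groups for $k\le n$, and in the jet groups $J^1(\R^k,\R^m)$.

\begin{theorem}[Compactness and boundary rectifiability]\label{thm:ff}
Suppose that $\G$ has a regular isotropic $k$-plane, and let
$\Omega\subset\G$ be open.
\begin{enumerate}
\item[(i)] Let $T_j$ be integer rectifiable currents of codimension $k$ in
$\Omega$, such that the masses of $T_j$ and $\partial T_j$ are locally
equibounded. Then a subsequence converges weakly to an integer rectifiable
current.
\item[(ii)] If $S$ is an integer rectifiable current of codimension $k-1$
in $\Omega$ and $\partial S$ has locally finite mass, then $\partial S$ is
integer rectifiable.
\end{enumerate}
\end{theorem}

For $k=1$, Rademacher's theorem is due to Franchi, Serapioni and Serra
Cassano in Heisenberg groups \cite{FSSC11}, and to Franchi, Marchi and
Serapioni in a class of groups that contains those of step two \cite{FMS}.
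Both proofs rest on De Giorgi's structure theorem, see \cite{FSSC03}. In
higher codimension, Vittone proved it in Heisenberg groups \cite{Vi}, and
Antonelli and Merlo proved it when $V$ is a normal subgroup \cite{AM}. On
the other hand, Julia, Nicolussi Golo and Vittone found nowhere
differentiable graphs, already in $\He^1\times\R$ \cite{JNGV}. We know of
no positive result for $k\ge2$ that does not reduce to \cite{Vi} or
\cite{AM}. For horizontal $V$ in step two, all these positive results are
cases of Theorem~\ref{thm:rad}.

Theorem~\ref{thm:ff} is the analogue of two theorems of Federer and Fleming
\cite{FF}. Rumin currents were introduced in Heisenberg groups in
\cite{FSSC07}. Their slices are studied in \cite{Ca}, and in low dimension
they are compared with classical currents in \cite{FP}. Julia and Pansu
\cite{JP} proved flat compactness of \emph{normal} currents in all Carnot
groups, and posed the goal of a theory of integral currents. For $k=1$,
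Theorem~\ref{thm:ff} follows from \cite{FSSC03}.

We do not classify all pairs $(\G,V)$. Proposition~\ref{prop:counter}
gives a necessary condition for the Rademacher property which is close in
form to \eqref{eq:adm}, but some cases lie between the two. One of them is
a complex line in the first complexified Heisenberg group.

\subsection{Outline of the argument}
Theorem~\ref{thm:rad} is proved in three steps.
\begin{enumerate}
\item A Lipschitz graph carries a current. At a Lebesgue point of its
orientation, every blowup is a graph with constant orientation. This step
follows Vittone \cite{Vi}.
\item We project the blowup along $H_i$ and obtain the boundary of a set.
Along $C(H_i)$ this set has constant normal. The rigidity step in De
Giorgi's theorem then shows that the blowup is invariant under $Z$.
\item The blowup is now a Euclidean graph. The orientation does not
determine its gradient, because it is defined only modulo an ideal. We show
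that it confines the gradient to a finite set, and also imposes an elliptic
system. So the blowup is a plane, and it is unique.
\end{enumerate}
For Theorem~\ref{thm:ff} we must first show that blowups exist and have a
single sheet. The last two steps are then similar.

\subsection{The role of the projections}
The proof of Theorem~\ref{thm:ff} shares its use of $\Z$-valued functions
with Del Nin's proof of the Euclidean boundary
rectifiability theorem \cite{DN}. The latter uses a cylindrical projection, which
keeps the coordinates along a plane and the distance from that plane. The
projection is proper, and it turns the current into a $\Z$-valued function.
If the plane is adapted to the orientation, then neither mass nor
approximate continuity is lost, and De Giorgi's theorem applies. No
deformation theorem and no structure theorem for unrectifiable sets is
needed, which makes the method suitable for Carnot groups.

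Write the points of $\G$ as $w\cdot v$, with $v\in V$ and $w$ in a
complementary subgroup. Our cylindrical projection is
$w\cdot v\mapsto(w,|v|)$. The resulting function counts the intersections
of the current with the cubes contained in the cosets of $V$. Unlike in
\cite{DN}, we have no $BV$ bound for it, since the projection does not
respect horizontal directions. We recover the two consequences of the $BV$
bound separately. Compactness in $L^1$ comes from a homotopy formula, and
together with integrality it gives the density bounds. Rigidity comes from
treating one pair of faces of the cube at a time: the derivatives along
$C(H_i)$ are still given by the current, and \eqref{eq:adm} says that these
directions are enough.

\section{Preliminaries on graphs and their currents}

\subsection{Groups and forms}
The product in $\G$ is $(x,t)(x',t')=(x+x',t+t'+\frac12[x,x'])$, the
dilations are $\delta_r(x,t)=(rx,r^2t)$, and $Q:=\dim E+2\dim Z$. We use
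the same letter for an element of $E\oplus Z$ and for the associated
left-invariant vector field. We fix a left-invariant homogeneous distance
$d$ with the Besicovitch covering property, which exists in step two
\cite{LDR}. The differentiation theorems then hold for all Radon measures.

Let $I\subset\Lambda E^*$ be the ideal generated by the forms
$\omega_\lambda$, and let $A^j:=\Lambda^jE^*/I^j$. We write $[n]$ for the
class of $n$ in $A^j$. The dual of $A^j$ is the kernel $P_j$ of the map
$b:\Lambda^jE\to Z\otimes\Lambda^{j-2}E$,
\[
b(x_1\wedge\dots\wedge x_j):=\sum_{p<q}(-1)^{p+q+1}[x_p,x_q]\otimes
x_1\wedge\dots\widehat{x_p}\dots\widehat{x_q}\dots\wedge x_j .
\]
In particular $P_j$ contains the $j$-vectors of isotropic $j$-planes.

Let $\theta^a$ be the left-invariant $1$-forms given by a basis of $Z^*$,
so that $d\theta^a=-\omega^a$ with $\omega^a\in I^2$. The \emph{vertical
degree} of a monomial form is its number of factors $\theta^a$. The
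\emph{horizontal part} $\gamma_H$ of a form $\gamma$ is its component of
vertical degree zero. If $d_H$ denotes the differential along $E$, then
\begin{equation}\label{eq:dH}
(d\gamma)_H\equiv d_H\gamma_H\pmod I.
\end{equation}

\subsection{Intrinsic graphs}\label{sec:graphs}
Let $V$ be isotropic with basis $v_1,\dots,v_k$, and set
$\vv:=v_1\wedge\dots\wedge v_k$ and $v(s):=\sum s_iv_i$. Fix a complement
$U$ of $V$ in $E$, and let $W:=U\oplus Z$. Let $e_1,\dots,e_k\in E^*$ be
dual to the $v_i$ and zero on $U$. Every point is uniquely
$p=w\cdot v(s)$ with $w=(y,t)\in W$, and the Haar measure is $dw\,ds$. The
measure $dw$ is an invariant measure on $\G/V$, and the image of a ball
$B_r(p)$ in $\G/V$ has measure $cr^{Q-k}$. In these coordinates
\begin{equation}\label{eq:fields}
v_i=\partial_{s_i},\qquad x=x^W+[v(s),x]\quad\text{for }x\in U,
\end{equation}
where $x^W$ is the left-invariant field of $W$.

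For $M\in\Hom(U,V)$ let $M_j:=e_j\circ M$, extended by zero on $V$, and
\[
n_M:=(e_1-M_1)\wedge\dots\wedge(e_k-M_k).
\]

The graph of a map $\phi$ from a subset of $W$ to $V$ is
$\Gamma=\{w\cdot\phi(w)\}$, and $\mu_\Gamma$ denotes the image of $dw$ on
$\Gamma$. The graph is \emph{intrinsic Lipschitz} if $|v|\le C\,d(0,w)$
whenever $p,q\in\Gamma$ and $p^{-1}q=w\cdot v$. It is \emph{intrinsically
differentiable} at $p$ if the maps whose graphs are
$\delta_{1/r}(p^{-1}\Gamma)$ converge locally uniformly, as $r\to0$, to a
map of the form $(y,t)\mapsto My$.

Let $\Fc(L,c)$ be the class of $L$-Lipschitz maps $f:\G\to\R^k$ such that
\[
\langle f(p\cdot v(s))-f(p),s\rangle\ge c|s|^2\qquad\text{for all }p,s.
\]
The zero set $\Gamma_f$ of such a map meets every coset of $V$ exactly
once. By \cite[Theorem~1.4]{Vi}, a nonempty set is an intrinsic Lipschitz
graph if and only if it is contained in some $\Gamma_f$ with $c>0$. So the
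notion does not depend on $U$, and we may work with entire graphs. The
class $\Fc(L,c)$ is convex, and it is stable under left mollification,
$f\mapsto\int\eta(q)f(q\,\cdot)\,dq$. Locally uniform convergence in
$\Fc(L,c)$ implies locally uniform convergence of the corresponding maps
$\phi$.

\subsection{The current of a graph}
For smooth $f\in\Fc(L,c)$ set
\[
n_f:=\frac{d_Hf_1\wedge\dots\wedge d_Hf_k}{\det(v_if_j)} .
\]
Then $|n_f|\le C(L,c)$ and $n_f(\vv)=1$. The measure $n_f\mu_{\Gamma_f}$ is
the horizontal part of the closed form
$\delta_0(f)\,df_1\wedge\dots\wedge df_k$. The following construction
appears in \cite{Vi} for Heisenberg groups.

\begin{lemma}[Current of a graph]\label{lem:current}
Every $\Gamma=\Gamma_f$ with $f\in\Fc(L,c)$ carries an $A^k$-valued measure
$\curr\Gamma=\tau_\Gamma\mu_\Gamma$, with $|\tau_\Gamma|\le C(L,c)$ and
$\tau_\Gamma(\vv)=1$, such that:
\begin{enumerate}
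\item[(a)] $\tau_\Gamma=[n_f]$ if $f$ is smooth.
\item[(b)] $\curr\Gamma$ depends only on $\Gamma$, and $\tau_\Gamma$ is
preserved by left translations and dilations. The map
$f\mapsto\curr{\Gamma_f}$ is weakly continuous for locally uniform
convergence in $\Fc(L,c)$.
\item[(c)] If $\phi(y,t)$ does not depend on $t$, then $\phi$ is Lipschitz
on $U$ and $\tau_\Gamma=[n_{\nabla\phi}]$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f,f'\in\Fc(L,c)$ be smooth, with graph maps $\phi,\phi'$, and set
$F^a:=(1-a)f+af'$ for $a\in[0,1]$. By the homotopy formula, the closed
forms of $f$ and $f'$ differ by $d\gamma$, where
\[
\gamma=\int_0^1\delta_0(F^a)\sum_j\pm(f'_j-f_j)\bigwedge_{l\ne j}dF^a_l\,da .
\]
We have $|F^a(w\cdot\phi(w))|\le C|\phi-\phi'|(w)$. Hence the zero of $F^a$
on the coset $wV$ lies within $C|\phi-\phi'|(w)$ of both graphs, and there
$|f-f'|\le C|\phi-\phi'|(w)$. This bounds the mass of $\gamma_H$. By
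\eqref{eq:dH}, for every $\psi\in C_c^\infty(\G;P_k)$,
\begin{equation}\label{eq:cont}
\big|\langle n_f\mu_{\Gamma_f}-n_{f'}\mu_{\Gamma_{f'}},\psi\rangle\big|
\le C(\psi,L,c)\sup_K|\phi-\phi'|,
\end{equation}
where $K$ is the projection of the support of $\psi$ to $W$. We can thus
define $\curr\Gamma$ as the limit along any smooth approximation in a fixed
class $\Fc(L,c)$, and \eqref{eq:cont} passes to the limit. This gives (a),
(b) and the stated properties of $\tau_\Gamma$.

For (c), let $p\in\Gamma$ lie over $y$ and set $q:=p\cdot(y'-y,0)$. By
$Z$-invariance, $q\cdot(\phi(y')-\phi(y))\in\Gamma$. Therefore
$|\phi(y')-\phi(y)|\le C|f(q)|\le C|y'-y|$. Now use the defining function
$(s_j-e_j(\phi(y)))_j$ and mollify $\phi$ in $U$.
\end{proof}

\section{Rademacher's theorem}

In Sections~\ref{sec:alg}--\ref{sec:proofrad} we fix a basis satisfying
\eqref{eq:adm} and write $C_i:=C(H_i)$. For $x\in E$, let $\zeta_j(x)$ be
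the $k$-vector obtained from $\vv$ by replacing $v_j$ with $x$.

\subsection{Planes with the same class}\label{sec:alg}
Different planes can have the same class in $A^k$. This already happens in
Heisenberg groups \cite{Vi}. The next lemma controls the ambiguity.

\begin{lemma}[Planes with the same class]\label{lem:alg}
For every $\tau\in A^k$ the set
$\Mc(\tau):=\{M\in\Hom(U,V):[n_M]=\tau\}$ is finite. The linear span of the
differences of its elements contains no map of rank one.
\end{lemma}

\begin{proof}
Assume that $\Mc(\tau)\ne\emptyset$. Replacing $U$ by the graph of one of
its elements, we may suppose that $0\in\Mc(\tau)$. So every $M\in\Mc(\tau)$
satisfies $n_M(\zeta)=n_0(\zeta)$ whenever $b\zeta=0$.

Let $K_i:=C_i\cap U$. Since $C_i=V\oplus K_i$, condition \eqref{eq:adm}
reads $Z=[v_i,K_i]+[K_i,K_i]$. Choose linear maps $a_i:Z\to K_i$ with
$z-[v_i,a_iz]\in[K_i,K_i]$. For $i\ne j$ define
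\[
m_{ij}(z):=M_j(a_iz).
\]
Let $v_{ij}$ be the product of the $v_l$ with $l\neq i,j$, with the sign
fixed by $v_i\wedge v_j\wedge v_{ij}=\vv$. Thus $v_{ji}=-v_{ij}$. For
$x\in U$ we have
\[
b\zeta_j(x)=\sum_{i\ne j}[v_i,x]\otimes v_{ij},\qquad
n_M(\zeta_j(x))=-M_j(x).
\]
For $x,x'\in K_i\cup K_j$ we have
\[
b(x\wedge x'\wedge v_{ij})=[x,x']\otimes v_{ij},\qquad
n_M(x\wedge x'\wedge v_{ij})=M_i(x)M_j(x')-M_j(x)M_i(x').
\]
The form $n_0$ vanishes on all these $k$-vectors.

If $x\in K_j$ then $b\zeta_j(x)=0$, so
\begin{equation}\label{eq:r1}
M_j|_{K_j}=0 .
\end{equation}
It follows that $n_M(x\wedge x'\wedge v_{ij})=0$ when $x,x'\in K_i$. Adding
vectors of this type to $\zeta_j(a_iz)$, we obtain a $k$-vector
$\xi_{ij}(z)$ with
\[
b\xi_{ij}(z)=z\otimes v_{ij},\qquad n_M(\xi_{ij}(z))=-m_{ij}(z),\qquad
n_0(\xi_{ij}(z))=0 .
\]
Hence $b$ vanishes on each of
\[
\xi_{ij}(z)+\xi_{ji}(z),\qquad
\zeta_j(x)-\sum_{i\ne j}\xi_{ij}([v_i,x]),\qquad
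a_iz\wedge a_jz\wedge v_{ij}-\xi_{ij}([a_iz,a_jz]).
\]
Evaluating $n_M$ on them gives, in this order,
\begin{align}
m_{ij}(z)&=-m_{ji}(z),\label{eq:r2}\\
M_j(x)&=\sum_{i\ne j}m_{ij}([v_i,x])\qquad(x\in U),\label{eq:r3}\\
m_{ij}(z)^2&=-m_{ij}([a_iz,a_jz]).\label{eq:r4}
\end{align}
In \eqref{eq:r4} we used \eqref{eq:r1} and \eqref{eq:r2}.

Let $q_1,\dots,q_N$ be the values of the $m_{ij}$ on a basis of $Z$. They
determine $M$ by \eqref{eq:r3}. By \eqref{eq:r4} they solve a fixed system
$q_l^2=\ell_l(q)$, with $\ell_l$ linear. On the solution set, every
polynomial agrees with a combination of square-free monomials. So there are
at most $2^N$ solutions.

The linear relations \eqref{eq:r1}--\eqref{eq:r3} hold on the span of
$\Mc(\tau)$. Suppose that $M$ satisfies them and that $M_i=c_i\xi$ for all
$i$, with $c_j\ne0$. Then $\xi$ vanishes on $K_j$ by \eqref{eq:r1}, so
$m_{ji}=0$ for all $i\ne j$. By \eqref{eq:r2} and \eqref{eq:r3} we get
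$M_j=0$, that is, $\xi=0$.
\end{proof}

\subsection{Projection to codimension one}
Let $\pi_i(w,s):=(w,s_i)$ be the projection onto $\G/H_i$. By
\eqref{eq:fields}, the fields in $C_i\oplus Z$ descend to $\G/H_i$. If
$\Gamma=\Gamma_f$ is the graph of $\phi=\sum\phi_iv_i$, then $\pi_i(\Gamma)$
bounds the set with indicator function
\[
u_i:=\mathbf 1_{\{s_i>\phi_i(w)\}} .
\]

\begin{lemma}[Orientation under projection]\label{lem:proj}
For every $x\in C_i$ we have
\[
xu_i=(\pi_i)_\#\big(\tau_\Gamma(\zeta_i(x))\,\mu_\Gamma\big)
\qquad\text{in $\G/H_i$.}
\]
\end{lemma}

\begin{proof}
Note that $\zeta_i(x)\in P_k$. If $f$ is smooth, then
$n_f=\bigwedge_jd_H(s_j-\phi_j)$ on $\Gamma$, because the two forms have
the same kernel and the same value on $\vv$. So
$n_f(\zeta_i(x))=x(s_i-\phi_i)$, and the formula is the chain rule. The
general case follows by approximation and Lemma~\ref{lem:current}(b), since
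the maps $\phi$ are locally equibounded.
\end{proof}

\begin{proposition}[Graphs with constant orientation]\label{prop:const}
If $\tau_\Gamma$ is a constant $\tau$, then $\phi(y,t)=My+\phi(0)$ for some
$M\in\Mc(\tau)$.
\end{proposition}

\begin{proof}
Let $N_i:=\{x\in C_i:\tau(\zeta_i(x))=0\}$, so that $C_i=N_i\oplus\R v_i$.
By Lemma~\ref{lem:proj}, $xu_i=0$ for $x\in N_i$, and $v_iu_i\ge0$. We now
argue as in \cite{FSSC03}. The function $u_i$ is invariant under
$[N_i,N_i]$. Conjugating $v_i$ by $\exp(ax)$, with $x\in N_i$, gives
$(v_i+a[x,v_i])u_i\ge0$ for all $a\in\R$. Hence $[x,v_i]u_i=0$. So $u_i$ is
invariant under $[C_i,C_i]=Z$. This holds for every $i$, so $\phi$ does not
depend on $t$.

By Lemma~\ref{lem:current}(c), $\nabla\phi\in\Mc(\tau)$ almost everywhere.
Let $\Pi$ be the orthogonal projection whose kernel is the span of the
differences of $\Mc(\tau)$. Then $\Pi\nabla\phi$ is constant, so
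$\operatorname{div}(\Pi\nabla\phi)=0$. By Lemma~\ref{lem:alg} this constant
coefficient system satisfies the Legendre--Hadamard condition, and so
$\phi$ is smooth. Its gradient takes values in a finite set, hence is
constant.
\end{proof}

\subsection{Proof of Rademacher's theorem}\label{sec:proofrad}
Let $\Gamma=\Gamma_f$, and let $p\in\Gamma$ be a Lebesgue point of
$\tau_\Gamma$ with respect to $\mu_\Gamma$, with value $\tau$. Almost every
point has this property. The maps $f_r(q):=r^{-1}f(p\,\delta_rq)$ belong to
$\Fc(L,c)$ and vanish at the origin, so they form a precompact family. Their
zero sets are $\Gamma_r:=\delta_{1/r}(p^{-1}\Gamma)$. Since
$\mu_\Gamma(B_r(p))\le Cr^{Q-k}$, for every $R$ we have
\[
\lim_{r\to0}\int_{B_R}|\tau_{\Gamma_r}-\tau|\,d\mu_{\Gamma_r}=0 .
\]
By Lemma~\ref{lem:current}(b), every limit of the graphs $\Gamma_r$ has
constant orientation $\tau$. By Proposition~\ref{prop:const} it is the graph
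of $(y,t)\mapsto My$ for some $M$ in the finite set $\Mc(\tau)$. The set of
limits is connected, because $r\mapsto\Gamma_r$ is a continuous precompact
path. So there is exactly one limit. \qed

\subsection{Sharpness}
We now replace $C(H)$ with the centralizer for a single form,
$C_\lambda(H):=\{x\in E:\omega_\lambda(x,H)=0\}$. The example below is that
of \cite{JNGV}, lifted from a quotient of $\G$.

\begin{proposition}[A necessary condition]\label{prop:counter}
Suppose that $\omega_\lambda$ vanishes on $C_\lambda(H)$ for some
$\lambda\ne0$ and some hyperplane $H\subset V$. Then there is a nowhere
differentiable intrinsic Lipschitz graph in the direction $V$.
\end{proposition}

\begin{proof}
Let $K:=\ker\omega_\lambda$. The assumption says that $H+K$ is a maximal
$\omega_\lambda$-isotropic subspace. So $V\subset H+K$, and there is a
nonzero $v\in V\cap K$. Take an $\omega_\lambda$-isotropic $U'\supset K$
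with $U'+H=E$, and choose the complement $U$ of $V$ inside $U'$. Let
$\beta:\R\to\R$ be $\frac12$-H\"older and such that
$\beta(a+h)-\beta(a)=o(|h|^{1/2})$ holds at no point $a$. A Weierstrass
function has these properties \cite{Ha}. Set
$\phi(y,t):=\beta(\lambda(t))v$.

The graph lies in the subgroup $U'\oplus Z$, on which
$(x,t)\mapsto\lambda(t)$ is a homomorphism. Let $p,q$ be the points of the
graph over $(y,t)$ and $(y',t')$, and write $p^{-1}q=(y'',t'')\cdot v''$.
Then $\lambda(t'')=\lambda(t')-\lambda(t)$, so
$|v''|\le C|t''|^{1/2}$. Thus the graph is intrinsic Lipschitz.
Differentiability at $p$ would give
$\phi(y,t+z)-\phi(y,t)=o(|z|^{1/2})$, which is false.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
(i) Here $E$ is a quaternionic vector space and $[x,x']$ is the imaginary
part of the Hermitian product. A real orthonormal basis of an isotropic
plane is orthonormal over the quaternions. So
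$[v_j,\sum_iv_iq_i]=\operatorname{Im}q_j$, and $V$ is regular.

(ii) The space $C(H_i)$ has codimension at most $(k-1)\dim Z$. So no
$\omega_\lambda$ with $\lambda\neq0$ vanishes on it, which is
\eqref{eq:adm}.

(iii) Suppose that no such $a$ exists. Then the projection $H^a$ of any
hyperplane $H\subset V$ has dimension less than $n_a$, for every $a$. The
centralizer of $H^a$ in the $a$-th factor has dimension greater than $n_a$,
so it generates the center of that factor. Hence $V$ is admissible. If
instead $\dim V^a=n_a<k$, choose $H$ with $H^a=V^a$, and apply
Proposition~\ref{prop:counter} to the $a$-th central coordinate.
\end{proof}

\section{Compactness and boundary rectifiability}

From now on $\G$ has a regular isotropic $k$-plane. Its subspaces are
regular too. We use three algebraic facts, which are proved in the
appendix.

\begin{lemma}[Regular planes]\label{lem:reg}
Let $V$ be a regular isotropic $k$-plane.
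\begin{enumerate}
\item[(a)] For $j\le k$, the cohomology of the Lie algebra of $\G$ in
degree $j$ is $A^j$.
\item[(b)] The isotropic planes in any neighborhood of $V$ span $P_k$.
\item[(c)] Every subspace of $E$ of codimension $k$ has a regular isotropic
complement.
\end{enumerate}
\end{lemma}

\subsection{Rumin currents}\label{sec:rumin}
Rumin's complex \cite{Ru} consists of functions with values in the
cohomology of the Lie algebra, with a left-invariant differential $d_c$.
There is a left-invariant differential operator
$\alpha\mapsto\tilde\alpha$ from Rumin forms to ordinary forms, which
commutes with dilations and satisfies
$d\tilde\alpha=\widetilde{d_c\alpha}$. By Lemma~\ref{lem:reg}(a), a Rumin
form $\alpha$ of degree $j\le k$ has values in $A^j$, and the horizontal
part of $\tilde\alpha$ represents $\alpha$. For $j<k$ we have $d_c=d_H$
modulo $I$. By homogeneity:
\begin{equation}\label{eq:order}
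\parbox{0.85\textwidth}{\emph{If $\alpha$ has degree $k$, the component of
$\tilde\alpha$ of vertical degree $r$ is a combination of horizontal
derivatives of $\alpha$ of order $r$. The component of $d\tilde\alpha$ of
vertical degree $r$ is a combination of horizontal derivatives of
$d_c\alpha$ of order at most $r$.}}
\end{equation}

A current $T$ of codimension $k$ is a Rumin $k$-form with distributional
coefficients, and $\partial T=\pm d_cT$, see \cite{JP}. It has locally
finite mass if it is a measure, $T=\tau\|T\|$ with $|\tau|=1$. It is
\emph{locally normal} if $\partial T$ is a measure as well.

Let $\Sigma=\{f=0\}$, where $f$ is a continuous map from an open set to
$\R^k$ whose horizontal differential is continuous and has rank $k$. Such
sets are the intrinsic $C^1$ submanifolds of codimension $k$. If $\eta_\eps$
is an approximate identity in $\R^k$, set
\[
\curr\Sigma:=\lim_{\eps\to0}\eta_\eps(f)\,
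[d_Hf_1\wedge\dots\wedge d_Hf_k]\,dp .
\]
Near a point where $\det(v_if_j)\ne0$ for an isotropic plane $V$, the set
$\Sigma$ is a graph in the direction $V$. Changing variables on each coset
gives
\begin{equation}\label{eq:sigma}
\curr\Sigma=\operatorname{sign}\det(v_if_j)\,[n_f]\,\mu_\Sigma .
\end{equation}
By Lemma~\ref{lem:reg}(c) this applies near every point of $\Sigma$, so the
limit exists. For smooth $\Sigma$ it is the usual current of integration.

A current is \emph{integer rectifiable} if it has the form
$\sum_im_i\curr{\Sigma_i}\res F_i$, with $m_i\in\Z$, Borel sets
$F_i\subset\Sigma_i$, and locally summable masses. In codimension zero we
mean a $\Z$-valued function in $L^1_\loc$.

\subsection{The cylindrical projection}
Let $T=\tau\mu$ have locally finite mass in $\Omega$. Let $V$ be any
isotropic $k$-plane with a basis, and let $\sigma:=\tau(\vv)\mu$. For the
cube $D_\rho:=\{v(s):|s|_\infty\le\rho\}$ define the \emph{counting
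function}
\[
u_\rho(g):=\int_{gD_\rho}T\qquad\text{on }\{g:gD_\rho\subset\Omega\}.
\]
A priori this is the measure given by
$\langle u_\rho,\psi\rangle=\iint_{D_\rho}\psi(pv^{-1})\,dv\,d\sigma(p)$.
The image of $\sigma$ under the cylindrical projection
$(w,s)\mapsto(w,|s-s_0|_\infty)$ is the derivative in $\rho$ of
$u_\rho(w\cdot v(s_0))$. So $u_\rho$ corresponds to the function to which
the current is projected in \cite{DN}.

\begin{lemma}[Compactness of counting functions]\label{lem:comp}
If $T$ is locally normal, then $u_\rho\in L^1_\loc$. If $T_j\to T$ weakly,
and the masses of $T_j$ and $\partial T_j$ are locally equibounded, then the
counting functions converge in $L^1_\loc$.
\end{lemma}

\begin{proof}
Suppose first that $T=\alpha$ is smooth. For $h=(x,t)$, let
$R_a(p):=p\cdot\delta_ah$. The velocity of this family is the
left-invariant field $Y_a=x+2at$. By Cartan's formula and Stokes' theorem,
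\[
\int_{gD_\rho}\alpha=\int_{gD_\rho}R_\eps^*\tilde\alpha
-\int_0^\eps\Big(\int_{g\partial D_\rho}R_a^*\iota_{Y_a}\tilde\alpha
+\int_{gD_\rho}R_a^*\iota_{Y_a}d\tilde\alpha\Big)\,da .
\]
Average in $h$ against a fixed $\eta\in C_c^\infty(\G)$ of integral one,
and call $u^\eps(g)$ the average of the first term on the right.

The cube and its faces are horizontal, so only horizontal parts contribute.
The pullback $R_a^*$ fixes $E^*$, and adds to each $\theta^b$ the
horizontal form $-a\,\omega^b(x,\cdot)$. Hence a component of vertical
degree $r$ enters with a factor $a^r$. By \eqref{eq:order} it contains at
most $r$ horizontal derivatives of $\alpha$ or of $d_c\alpha$, evaluated at
$p\cdot\delta_ah$. Integrating by parts in $h$ removes each derivative at
the cost of a factor $a^{-1}$. So each averaged integrand has the form
\[
\int\kappa(h)\,\alpha(p\cdot\delta_ah)\,dh\qquad\text{or}\qquad
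\int\kappa(h)\,d_c\alpha(p\cdot\delta_ah)\,dh .
\]
The kernels $\kappa$ are smooth, supported in the support of $\eta$, and
bounded independently of $a\le1$. Let $K$ be a compact subset of the domain
of $u_\rho$. For small $\eps$ and a fixed compact set $K'\subset\Omega$ we
obtain
\[
\|u_\rho-u^\eps\|_{L^1(K)}\le C\eps\,(\|T\|+\|\partial T\|)(K'),\qquad
\|u^\eps\|_{C^1(K)}\le C_\eps\|T\|(K').
\]
Left mollification commutes with $d_c$. So these bounds extend to locally
normal $T$, with the total variation on the left of the first one. Thus
$u_\rho$ is locally a limit of smooth functions in total variation, and it
belongs to $L^1_\loc$. The same bounds give precompactness in $L^1_\loc$.
\end{proof}

Let $T$ be locally normal, and work in a product neighborhood in the
coordinates $(w,s)$. If $N\subset W$ is a null Borel set, the convolution of
the measure $\sigma(N\times\cdot)$ with the indicator of any small cube
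vanishes, because $u_\rho\in L^1_\loc$. Hence $\sigma(N\times\cdot)=0$. We
can therefore disintegrate
\[
\sigma=\sigma_w\,dw,\qquad u_\rho(w\cdot v(s))=\sigma_w(s+[-\rho,\rho]^k).
\]

We say that $T$ has \emph{integer slices} if all its counting functions,
for all isotropic $k$-planes and bases, are $\Z$-valued functions in
$L^1_\loc$. In this case, for almost every $w$, the measure $\sigma_w$ is a
locally finite sum of Dirac masses with integer weights. Indeed, a point
with $|\sigma_w|(\{s\})<1$ has a neighborhood of total variation less than
one. Almost all small cubes with rational $\rho$ in it have measure zero,
so $\sigma_w$ vanishes there. The support is thus discrete, and small cubes
show that the weights are integers.

Integer rectifiable currents have integer slices. This follows from
\eqref{eq:sigma} on the part of $\Sigma_i$ where $\det(v_if_j)\neq0$. On
the rest, the $\vv$-component of $\curr{\Sigma_i}$ is zero.

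\subsection{Cycles with one sheet}
The next result replaces Proposition~\ref{prop:const}. This time the graph
is only measurable, and it may have holes.

\begin{proposition}[Cycles with one sheet]\label{prop:sheet}
Let $V$ be regular and $m\in\Z\setminus\{0\}$. Let $T=m\tau\mu$ be a cycle
in $\G$ with integer slices, where $\tau\in A^k$ is constant,
$\tau(\vv)=1$, and
\[
\mu=\int_B\delta_{w\cdot\phi(w)}\,dw
\]
for a set $B\subset W$ of positive measure and a measurable $\phi:B\to V$.
Then, up to null sets, $B=W$ and $\phi(y,t)=My+\mathrm{const}$ with
$M\in\Mc(\tau)$.
\end{proposition}

\begin{proof}
\emph{Step 1: projection to codimension one.} Let $H=\ker e$ be any
hyperplane of $V$, with basis $h_1,\dots,h_{k-1}$. Let $\tilde\alpha$ be
the closed form associated with $\tau\mu$. For $Y\in C(H)\oplus Z$ set
$a(Y):=\tilde\alpha(Y,h_1,\dots,h_{k-1})$. If $x\in C(H)$ then
$a(x)=n(x)\mu$, where $n(x):=\tau(x\wedge h_1\wedge\dots\wedge h_{k-1})$.
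Choose $v\in V$ with $n(v)=1$. Since $d\tilde\alpha=0$,
\[
Ya(Y')-Y'a(Y)-a([Y,Y'])
=\sum_l\pm h_l\,\tilde\alpha(Y,Y',h_1,\dots,\widehat{h_l},\dots,h_{k-1}).
\]
Take $x\in C(H)$ with $n(x)=0$, and let $z:=[x,v]$. Apply the identity to
the pairs $(x,v)$, $(x,z)$ and $(v,z)$, and eliminate $a(z)$. By
\eqref{eq:order},
\begin{equation}\label{eq:two}
x^2\mu=\sum_lh_lL_l\mu,\qquad z\mu-vx\mu=\sum_lh_lL'_l\mu,
\end{equation}
for some left-invariant horizontal vector fields $L_l,L_l'$.

Let $\nu$ be the image of $\mu$ in $\G/H$. It is a Radon measure, because
$\mu$ has at most unit mass on each coset of $V$. Test \eqref{eq:two} with
$\psi\chi_R$, where $\psi\in C_c^\infty(\G/H)$ and $\chi_R$ is a cutoff at
scale $R$ in the coordinates of $H$. The derivatives of $\chi_R$ are
$O(1/R)$ and tend to zero pointwise, being eventually zero at each point.
By \eqref{eq:fields} the coefficients of $L_l,L_l'$ are $O(R)$ on the
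support of $\psi\chi_R$. Dominated convergence gives
\[
x^2\nu=0,\qquad z\nu=vx\nu .
\]
For $\psi\ge0$, the integral against $\nu$ of $\psi$ composed with the flow
of $x$ is an affine nonnegative function of time. It is therefore constant.
So $x\nu=0$, and then $z\nu=0$.

\emph{Step 2: $\phi$ is a polynomial.} By regularity $[v,C(H)]=Z$, so $\nu$
is $Z$-invariant. Since $e$ is arbitrary, $B$ and $\phi$ are $Z$-invariant,
and we regard them as defined in $U$. By regularity again we can write
\[U=(C(V)\cap U)\oplus(V^*\otimes Z),\qquad
[v',e\otimes z]=e(v')z\quad\text{for }v'\in V .
\]
Let $\Delta_x$ denote the increment by $x$. Step 1 says that, for
$x\in(C(V)\cap U)+e\otimes Z$, the set $B$ is invariant under translation
by $x$ and $\Delta_x(e\circ\phi)$ is constant. These vectors span $U$, so
$B=U$.

Fix $i\ne j$ and $z\in Z$. Using the last property for $e=e_i$, $e_j$ and
$e_i+e_j$, we find that
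$\Delta_{e_j\otimes z}\phi_i+\Delta_{e_i\otimes z}\phi_j$ is constant.
Applying $\Delta_{e_j\otimes z'}$ gives
$\Delta_{e_j\otimes z'}\Delta_{e_j\otimes z}\phi_i=0$. So the second
increments of $\phi$ vanish in every coordinate direction. A measurable
function with this property is affine on almost every coordinate line,
hence agrees almost everywhere with a polynomial.

\emph{Step 3: $\phi$ is affine.} The graph $\Gamma$ is now smooth. Let
$\vv'$ be the $k$-vector of an isotropic basis. By \eqref{eq:sigma}, the
slices of $T$ in the direction $\vv'$ have weights
$\pm m\tau(\vv')/n_{\nabla\phi(y)}(\vv')$ wherever the denominator is
nonzero. By continuity this ratio is an integer at all such $y$. For fixed
$y$ it is continuous in $\vv'$, so $\tau(\vv')=n_{\nabla\phi(y)}(\vv')$ for
$\vv'$ near $\vv$. Lemma~\ref{lem:reg}(b) gives
$\nabla\phi(y)\in\Mc(\tau)$. This set is finite by Lemma~\ref{lem:alg}, so
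$\nabla\phi$ is constant.
\end{proof}

\subsection{A rectifiability criterion}
The use of isolated points of the slices in the next proof goes back to
White \cite{Wh}. The final application of Whitney's theorem is as in
\cite{MSSC}.

\begin{theorem}[Rectifiability criterion]\label{thm:crit}
A locally normal current of codimension $k$ with integer slices is integer
rectifiable.
\end{theorem}

\begin{proof}
Write $T=\tau\mu$ with $\mu=\|T\|$. By Lemma~\ref{lem:reg}(b), finitely
many regular planes span $P_k$. So it suffices to fix a regular $V$ and to
consider the set $\{\tau(\vv)\ne0\}$. Up to a $\mu$-null set, it is covered
by the Borel sets
\[
F_{m,l}:=\big\{w\cdot v(s):\ \sigma_w(\{s\})=m,\text{ and $\sigma_w$ has no
other atom within $1/l$ of $s$}\big\},
\]
where $m\in\Z\setminus\{0\}$ and $l\ge1$. Fix $F=F_{m,l}$. By the
differentiation theorems, $\mu$-almost every $p\in F$ is a Lebesgue point
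of $\tau$ and of $\mathbf 1_F$, with $\tau_0:=\tau(p)$ satisfying
$\tau_0(\vv)\ne0$, and moreover
\begin{equation}\label{eq:good}
\limsup_{r\to0}\frac{\|\partial T\|(B_r(p))}{\mu(B_r(p))}<\infty,\qquad
\liminf_{r\to0}\frac{\mu(B_r(p))}{r^Q}>0 .
\end{equation}
Fix such a point. Let $T_r$ be the pullback of $T$ by
$q\mapsto p\,\delta_rq$. It has integer slices, and its mass measure is
$\mu_r(A)=r^{k-Q}\mu(p\,\delta_rA)$. The components of $d_c$ have order at
least one, so for every $R$ and all small $r$
\begin{equation}\label{eq:bd}
\|\partial T_r\|(B_R)\le Cr\,\mu_r(B_R).
\end{equation}

\emph{Step 1: upper density.} For small $r$, the set $F\cap B_r(p)$ meets
each coset of $V$ at most once. Therefore
\[
(|\tau_0(\vv)|+o(1))\,\mu(B_r(p))=|\sigma|(F\cap B_r(p))\le C|m|r^{Q-k}.
\]

\emph{Step 2: lower density.} Fix $N>1$ so large that the domain of the
counting function $u_1$ of a current in $B_N$ contains
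$\overline B_1\cdot D_1$. We claim that there is $\eps>0$ such that, for
all small $r$,
\begin{equation}\label{eq:decay}
\mu_r(B_N)\le\eps\quad\Longrightarrow\quad
\mu_r(B_1)\le N^{-Q-1}\mu_r(B_N).
\end{equation}
Otherwise there are $r_j\to0$ with $c_j:=\mu_{r_j}(B_N)\to0$ and
$\mu_{r_j}(B_1)>N^{-Q-1}c_j$. Along a subsequence, $T_{r_j}/c_j$ converges
in $B_N$ to $\tau_0\mu_\infty$, where $\mu_\infty\ge0$ and
$\mu_\infty(\overline B_1)>0$. Let $u^j$ be the counting function of
$T_{r_j}$ for $\rho=1$. By \eqref{eq:bd} and Lemma~\ref{lem:comp},
$u^j/c_j$ converges in $L^1_\loc$. The limit is nonzero, since
$\tau_0(\vv)\mu_\infty$ has a sign. But $u^j$ is $\Z$-valued and
$\|u^j\|_{L^1}\le Cc_j$. So the measure of $\{u^j\ne0\}$ tends to zero, and
the limit must vanish. This proves \eqref{eq:decay}.

If the hypothesis of \eqref{eq:decay} holds for some small $r$, then by its
conclusion it holds for $r/N$. Iterating gives
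$\mu(B_{N^{-i}r}(p))\le CN^{-i(Q+1)}$, against \eqref{eq:good}. Hence
$\liminf_{r\to0}r^{k-Q}\mu(B_r(p))>0$.

\emph{Step 3: blowups.} By Steps 1 and 2 the family $T_r$ is precompact as
$r\to0$. Every limit is a cycle $\tau_0\mu_\infty$ whose support contains
the origin. It has integer slices by Lemma~\ref{lem:comp}. For fixed $\rho$
and small $r$, the counting function of the rescaling of $T\res F$ takes
only the values $0$ and $m$. It differs from that of $T_r$ by a function
that tends to zero in $L^1_\loc$, because $p$ is a density point of $F$. So
the counting functions of the limit, in the direction $V$, take only the
values $0$ and $m$. Almost every slice is then either zero or a single atom
of weight $m$.

By Proposition~\ref{prop:sheet}, the limit is $m[n_M]\mu_\Gamma$. Here
$\Gamma$ is the graph of $(y,t)\mapsto My$, and $M$ belongs to the finite
set $\Mc(\tau_0/\tau_0(\vv))$. The set of limits is connected, so the limit
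is unique. We call its slope $M(p)$. It is a measurable function of $p$.

\emph{Step 4: rectifiability.} Let $\ell_p:\G\to\R^k$ be the homomorphism
with components $e_j-M_j(p)$. By the theorems of Lusin and Egorov, we can
cover $\mu$-almost all of $F$ by countably many disjoint compact sets $F'$
with the following properties. On $F'$ the map $M$ is continuous, and
$\mu(B_r(p))\ge cr^{Q-k}$ for all $p\in F'$ and $r<r_0$. Moreover, for
every $\eps>0$,
\[
r^{k-Q}\mu\big(\{q\in B_r(p):|\ell_p(p^{-1}q)|>\eps r\}\big)\to0
\qquad\text{uniformly for }p\in F'.
\]
Suppose that $p,q\in F'$, $r=d(p,q)$ and $|\ell_p(p^{-1}q)|>3\eps r$. Then
a ball of radius comparable to $\eps r$ around $q$ lies in the above set
for the radius $2r$. This is impossible for small $r$. So
$\ell_p(p^{-1}q)=o(d(p,q))$ uniformly on $F'$. Whitney's extension theorem
in Carnot groups \cite{FSSC03} now gives a map $f:\G\to\R^k$ with
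continuous horizontal differential, such that $f=0$ and $d_Hf(p)=\ell_p$ on
$F'$. Near $F'$, its zero set is an intrinsic $C^1$ submanifold $\Sigma$.

Locally $\Sigma$ meets each coset of $V$ at most once. Since $F'\subset F$,
we get $\sigma\res F'=m\,\mu_\Sigma\res F'$. On $F'$ we also have
$\tau/\tau(\vv)=[n_{M(p)}]=[n_f]$. By \eqref{eq:sigma},
$T\res F'=m\curr\Sigma\res F'$. Summing over a disjoint family of such sets
completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ff}}
(i) A subsequence converges weakly to a locally normal current $T$. Each
$T_j$ has integer slices, and so does $T$ by Lemma~\ref{lem:comp}. Now
apply Theorem~\ref{thm:crit}.

(ii) The current $\partial S$ is locally normal, since its boundary is
zero. Apply Stokes' theorem to the left mollifications of $S$ on the cube
$gD_\rho$, and pass to the limit. We find that the counting function of
$\partial S$ at $g$ is a signed sum of the counting functions of $S$ for
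the isotropic planes $H_i$, evaluated at $g\cdot(\pm\rho v_i)$. These are
$\Z$-valued. So $\partial S$ has integer slices, and Theorem~\ref{thm:crit}
applies. \qed

\medskip
As a consequence, the Plateau problem is solvable in codimension $k$. If
$T_0$ is integer rectifiable with finite mass, then some integer
rectifiable $T$ minimizes the mass under the constraint
$\partial T=\partial T_0$. It suffices to apply (i) to the cycles
$T_j-T_0$, for a minimizing sequence $T_j$.

\appendix
\section{Regular planes}

We prove Lemma~\ref{lem:reg} by comparing $\G$ with a jet group. The link
between regular planes and Rumin's complex is in the spirit of
\cite{Gr,Ru}, and the computation in (a) is a case of Kostant's Laplacian
method.

Let $m=\dim Z$. By regularity, the covectors
$y_{ia}:=\omega^a(v_i,\cdot)|_U$ are linearly independent. Complete them to
a basis of $U^*$ with covectors $\kappa_l$. Then
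\[
\omega^a=\omega_0^a+\varrho^a,\qquad
\omega_0^a:=\sum_ie_i\wedge y_{ia},\qquad\varrho^a\in\Lambda^2U^* .
\]

\begin{proof}[Proof of (a)]
The differential of the Lie algebra is $-\sum_a\omega^a\wedge\iota_a$,
where $\iota_a$ removes the factor $\theta^a$. It lowers the vertical
degree by one, and its cohomology in vertical degree zero is $A^j$. We must
show that there is no cohomology in vertical degree $r\ge1$ and total
degree at most $k$. Rescaling $U^*$ and the $\theta^a$ replaces $\varrho^a$
by $\eps\varrho^a$. So it suffices to show that the Laplacian $\Delta$ of
$\sum_aL_a\iota_a$, with $L_a:=\omega^a_0\wedge$, is positive definite in
these degrees. We use the scalar product for which the monomials are
orthonormal.

Consider forms with $N_e$ factors $e_i$, $N_y$ factors $y_{ia}$ and $r$
factors $\theta^a$. The anticommutation rules give
\[
[L_b^*,L_a]=\delta_{ab}(k-N_e)-E_{ab},\qquad
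E_{ab}:=\sum_iy_{ia}\wedge\iota_{y_{ib}},
\]
where $\iota_{y_{ib}}$ removes the factor $y_{ib}$. Therefore
\[
\Delta=\sum_aL_aL_a^*+r(k-N_e)-\sum_{a,b}E_{ab}\,\theta^b\wedge\iota_a .
\]
View forms as tensors. The last operator is then the sum, over all pairs
made of one $y$-factor and one $\theta$-factor, of the isometry that
exchanges their indices $a$ and $b$. Its norm is at most $rN_y$. Hence
$\Delta\ge r(k-N_e-N_y)$. This is positive when $r\ge1$ and
$r+N_e+N_y\le k$.
\end{proof}

\begin{proof}[Proof of (b)]
We use the structure theorem for contact forms \cite[Chapter~2]{Kr}. It
states that a form of degree at most $k$ on $J^1(\R^k,\R^m)$, whose
pullback by the $1$-jet of every map vanishes, belongs to the ideal
generated by the contact $1$-forms and their differentials.

Let $\mathcal S$ be the space of $S\in\Hom(V,U)$ such that $y_{ia}(Sv_j)$ is
symmetric in $i,j$. We claim that a $k$-covector which vanishes on the
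graphs of all $S\in\mathcal S$ lies in the ideal generated by the
$\omega_0^a$. Write it as $\sum_J\kappa_J\wedge\tau_J$, where $\tau_J$
involves only the $e_i$ and the $y_{ia}$. Since the components
$\kappa_l\circ S$ are arbitrary, each $\tau_J$ vanishes on all these
graphs. In the variables $e_i,y_{ia}$ the graphs are the tangent planes of
$1$-jets, so the claim follows from the theorem just quoted.

By regularity, the equations $[v_i+Sv_i,v_j+Sv_j]=0$, $i<j$, have
surjective differential at $S=0$. So the isotropic planes near $V$ form a
manifold with tangent space $\mathcal S$. Suppose that
$\tau\in\Lambda^kE^*$ vanishes on them. Let $\tau_p$ be its component with
the least number $p$ of factors in $U^*$. Evaluating $\tau$ on isotropic
graphs of maps $\eps S+O(\eps^2)$ shows that $\tau_p$ vanishes on the graph
of every $S\in\mathcal S$. Hence $\tau_p=\sum_a\omega_0^a\wedge\eta_a$,
where each $\eta_a$ has $p-1$ factors in $U^*$. The form
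$\tau-\sum_a\omega^a\wedge\eta_a$ still vanishes on the same planes, and
all its components have more than $p$ factors in $U^*$. By induction,
$\tau\in I$.
\end{proof}

\begin{proof}[Proof of (c)]
Let $N\subset E^*$ be the annihilator of the given subspace. Choose a
regular plane $V$ for which the restriction map $N\to V^*$ has maximal
rank. If the rank is less than $k$, there are a nonzero $v\in V$ killed by
$N$ and a nonzero $\xi\in N$ vanishing on $V$. The spaces $C(\ker e)$, for
$e\in V^*$ with $e(v)=1$, contain $C(V)+e\otimes Z$, so they span $E$.
Hence $\xi(x)\ne0$ for some such $e$ and some $x\in C(\ker e)$. For small
$\eps\ne0$ the plane $\ker e\oplus\R(v+\eps x)$ is isotropic and regular,
and the restriction of $N$ to it has larger rank. This is a contradiction.
\end{proof}

\end{document}
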